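\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\ko}{\mathcal O}
\newcommand{\kt}{\mathcal T}
\newcommand{\kv}{\mathcal V}
\newcommand{\kx}{\mathcal X}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\id}{{\rm id}}

\begin{document}

\title[Involutions of Calabi--Yau threefolds]{Involutions of Calabi--Yau threefolds and Chow groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bloch--Beilinson conjectures predict that an involution of a Calabi--Yau threefold acts on zero-cycles of degree zero by the same sign as on the holomorphic three-form. We prove this for every involution that preserves a genus one fibration, and for a class of complete intersections. The classification of involutions of rational surfaces reduces the first problem to four families of Weierstrass models. There, the Ax--Schanuel theorem produces moving curves, and these are spread out to give the required rational equivalences.
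\end{abstract}
\maketitle

\subsection{}
Let $X$ be a Calabi--Yau threefold, by which we mean a smooth complex projective threefold with trivial canonical bundle and finite fundamental group. Neither $X$ nor any of its \'etale covers has non-zero holomorphic one- or two-forms. So the group $\CH_0(X)_0$ of zero-cycles of degree zero should be governed by the three-form $\Omega$ alone. For involutions the prediction reads as follows.

\begin{conjecture}\label{conj}
Let $f$ be an involution of $X$ with $f^*\Omega=\varepsilon\Omega$, where $\varepsilon=\pm1$. Then $f_*=\varepsilon\cdot\id$ on $\CH_0(X)_0$.
\end{conjecture}

We call $f$ \emph{symplectic} if $\varepsilon=1$. In that case the conjecture says that every point $x$ is rationally equivalent to $f(x)$. The converse implication, from zero-cycles to forms, is due to Mumford and Roitman, see \cite{Vbook}.

\subsection{}
A \emph{genus one fibration} is a surjective morphism $X\to B_0$ with connected fibres onto a normal projective surface. Its general fibre has genus one by adjunction, and we do not require a section. Most known Calabi--Yau threefolds have a birational model with such a fibration, cf.\ \cite{HT}. We say that $f$ preserves the fibration if it descends to $B_0$. Our main result is:

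\begin{theorem}\label{thm:main}
Conjecture \ref{conj} holds for every involution of a Calabi--Yau threefold that preserves a genus one fibration.
\end{theorem}

There is no genericity assumption, and $f$ may act freely. The method also applies to threefolds without fibrations.

\begin{theorem}\label{thm:ci}
Let $M$ be a smooth projective variety with a cell decomposition and an involution $f$. Let $X\subset M$ be a Calabi--Yau threefold which is a complete intersection of pull-backs of very ample divisors on $M/f$. Assume that $f|_X$ is symplectic, has a fixed point, and acts non-trivially on $H^3(X,\QQ)$. Then $f_*=\id$ on $\CH_0(X)$.
\end{theorem}

\subsection{}
For K3 surfaces the analogous question has been answered. Huybrechts and Kemeny \cite{HK} treated one series of symplectic involutions by means of invariant genus one curves. Voisin \cite{Vinv} settled all involutions and Huybrechts \cite{Huy} all finite orders. For infinite order see Li, Yu and Zhang \cite{LYZ} and Chen and Li \cite{CL}. A proof of Bloch's conjecture for surfaces with $p_g=0$ is given in the preprint \cite{OAI}. None of these results is used here.

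In dimension three, Voisin \cite{V92} dealt with quintics invariant under an involution. A difficulty appears that surfaces do not have. For a symplectic involution of a K3 surface, the anti-invariant cohomology is algebraic by the Lefschetz $(1,1)$-theorem. For a threefold, one has to find families of curves that account for the anti-invariant part of $H^3$, although curves on $X$ have expected dimension zero. Once such families are available, the spreading method of \cite{Vci} yields statements about Chow groups of complete intersections.

\subsection{}
The proof of Theorem \ref{thm:main} starts by passing to the Jacobian fibration, as Bloch, Kas and Lieberman \cite{BKL} did for surfaces. If the involution fixes a curve in a suitable model of the base, a quotient of the Jacobian fibration is rationally connected and the theorem follows (Section \ref{sec:jac}). Otherwise, the Jacobian fibration belongs to one of four families over Hirzebruch surfaces (Section \ref{sec:special}).

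For these we need moving curves. In Section \ref{sec:curves} they are found as anti-invariant divisors on invariant surfaces of large degree. The fixed curves of $f$ give these surfaces more moduli than anti-invariant two-forms, and the Ax--Schanuel theorem turns this inequality into an existence statement. The use of Noether--Lefschetz loci to produce curves on Calabi--Yau threefolds goes back to Voisin, cf.\ \cite{V92,Vgriff}. The use of Ax--Schanuel to produce Hodge loci follows \cite{BKU,ES,KU}. Section \ref{sec:spread} is a variant of the argument of \cite{Vci}.

We do not prove Conjecture \ref{conj} for all Calabi--Yau threefolds, nor its analogue for automorphisms of higher order. Section \ref{sec:comments} explains where the method stops.

By Roitman's theorem $\CH_0(X)$ is torsion free, so from now on Chow groups have rational coefficients. Superscripts $\pm$ denote eigenspaces of the involution.

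\section{Genus one fibrations}\label{sec:jac}

\begin{lemma}\label{lem:rational}
Every smooth projective surface $Z$ that is rationally dominated by a Calabi--Yau threefold $X$ is rational.
\end{lemma}

\begin{proof}
Clearly $p_g(Z)=q(Z)=0$. Resolve the map and pass to its Stein factorization. The general fibre is a curve of positive genus, because $X$ is not uniruled. Subadditivity of the Kodaira dimension \cite{Vie} gives $\kappa(Z)\le0$. If $Z$ were birational to an Enriques surface, its K3 cover would produce a non-zero two-form on an \'etale cover of $X$. Hence $Z$ is rational.
\end{proof}

A \emph{Weierstrass datum} $(B,g,a,b)$ consists of a smooth projective rational surface $B$, an automorphism $g$ with $g^2=\id$, and $g$-invariant sections
$$a\in H^0(B,\omega_B^{-4}),\qquad b\in H^0(B,\omega_B^{-6}),\qquad 4a^3+27b^2\ne0.$$
Let $W\to B$ be the projective Weierstrass fibration $y^2=x^3+ax+b$, where $x$ and $y$ take values in $\omega_B^{-2}$ and $\omega_B^{-3}$. It is a hypersurface in a smooth variety and its singular locus has dimension at most one. So $W$ is normal and Gorenstein, and it carries a nowhere vanishing three-form $\Omega_W$.

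The action of $g$ on $\omega_B$ defines a lift $\tilde g$ to $W$, which preserves $\Omega_W$. We write $-\tilde g$ for its composition with $y\mapsto -y$, and $\widetilde W$ for an equivariant resolution of $W$. Since the zero section is a rational surface, $y\mapsto-y$ acts as $-\id$ on $\CH_0(\widetilde W)_0$.

\begin{proposition}\label{prop:jac}
Let $f$ be an involution of a Calabi--Yau threefold $X$ with $f^*\Omega=\varepsilon\Omega$ that preserves a genus one fibration. Then there are a Weierstrass datum and a dominant rational map $\varphi:X\dashrightarrow W$ such that
$$\varphi\circ f=(\varepsilon\tilde g)\circ\varphi,\qquad \varphi^*\Omega_W\in\CC^*\cdot\Omega,\qquad \varphi_*:\CH_0(X)\cong\CH_0(\widetilde W).$$
\end{proposition}

\begin{proof}
Let $B\to B_0$ be the minimal resolution of the base and $g$ the induced automorphism. By Lemma \ref{lem:rational}, $B$ is rational. Let $J$ be the Jacobian of the generic fibre. The form $\Omega$ identifies the line of invariant differentials of $J$ with the generic fibre of $\omega_B^{-1}$. The Weierstrass coefficients of $J$ thereby become rational sections $a$ and $b$ of $\omega_B^{-4}$ and $\omega_B^{-6}$. They are unchanged if $\Omega$ is replaced by $-\Omega$, so they are $g$-invariant.

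Consider the generic point of a curve in $B_0$. Over it, $X$ is regular with trivial relative canonical bundle. By Kodaira's formula the fibre is not multiple. So, \'etale locally, $X$ is the minimal regular model of $J$ and $\Omega$ gives a N\'eron differential. It follows that $a$ and $b$ are regular in codimension one on $B_0$. Every exceptional curve $E$ of $B\to B_0$ satisfies $(K_B.E)\geq0$. The negativity lemma then shows that $a$ and $b$ are regular on $B$.

Choose an $f$-invariant divisor $D$ of degree $d>0$ on the generic fibre and put $\varphi(p)=dp-D\in J$. Then $\varphi^*\Omega_W=d\,\Omega$. The involution of $J$ induced by $f$ differs from $\tilde g$ by an automorphism of the elliptic curve $J$, which multiplies the invariant differential by $\varepsilon$. This gives the first equality. Finally, points in a general fibre of $\varphi$ differ by torsion on a genus one curve. Hence both $\varphi^*\varphi_*$ and $\varphi_*\varphi^*$ are multiplication by $d^2$ on zero-cycles.
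\end{proof}

We call such a datum a \emph{model} of $(X,f)$. Theorem \ref{thm:main} amounts to
\begin{equation}\label{eqn:goal}
\tilde g_*=\id\quad\text{on }\CH_0(\widetilde W).
\end{equation}

For any model, $\Omega_W$ extends holomorphically to $\widetilde W$, since its pull-back to $X$ is holomorphic. Thus $W$ has canonical singularities. A model remains a model if we contract an orbit of disjoint $(-1)$-curves in $B$. The same holds if we blow up a fixed point at which $a$ and $b$ have multiplicities at least $4$ and $6$.

\begin{proposition}\label{prop:curve}
If $(X,f)$ has a model in which $g$ fixes a curve pointwise, then \eqref{eqn:goal} holds.
\end{proposition}

\begin{proof}
We may assume $g\neq\id$. Along the fixed curve, $g$ acts by $-1$ on $\omega_B$. Therefore $-\tilde g$ fixes the surface in $W$ above this curve pointwise. Let $Y=W/\langle-\tilde g\rangle$. By the ramification formula, $K_Y$ has negative degree on a general complete intersection curve. So $Y$ is uniruled by \cite{MM}.

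The base of the maximal rationally connected fibration of a resolution $\widetilde Y$ has dimension at most two and is dominated by $X$. It is rational by Lemma \ref{lem:rational} and $H^1(X,\ko)=0$. Hence $\CH_0(\widetilde Y)_0=0$, which means that $-\tilde g$ acts as $-\id$ on $\CH_0(\widetilde W)_0$. So $\tilde g$ acts trivially there. It also fixes the class of a point on the zero section.
\end{proof}

\section{Moving curves on Calabi--Yau threefolds}\label{sec:curves}

In this section $X$ is a smooth projective threefold with $\omega_X\cong\ko_X$ and $H^1(X,\ko_X)=0$, and $f$ is a symplectic involution with non-empty fixed locus $F$. At a fixed point the eigenvalues of $f$ are $(1,-1,-1)$, so $F$ is a disjoint union of smooth curves. Put $N=H^3(X,\QQ)^-$. It has Hodge types $(2,1)$ and $(1,2)$, and we write $\dim N=2m$.

\begin{proposition}\label{prop:moving}
There are a smooth projective curve $C$ and a cycle $\gamma\in\CH^2(C\times X)$ with $\gamma_*H^1(C,\QQ)=N$.
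\end{proposition}

Let $A$ be the pull-back of a very ample line bundle on $X/f$, chosen such that $H^0(A)^-$ generates $I_F\otimes A$. Let $L=A^k$ with $k\gg0$, and let $T\subset\PP(H^0(L)^+)$ be the open set of smooth surfaces $S_t$. They satisfy $\omega_{S_t}\cong L|_{S_t}$ and $H^1(S_t,\QQ)=0$. Set
$$V_t=H^3(X\setminus S_t,\QQ)^-,\qquad H_t=\ker\big(H^2(S_t,\QQ)\to H^4(X,\QQ)\big)^-.$$
The $V_t$ form an admissible, graded polarizable variation of mixed Hodge structure on $T$. We denote its flat algebraic bundle by $\kv$. The residue gives an exact sequence
$$0\to N\to V_t\to H_t(-1)\to0.$$

Since $H_t^{2,0}\cong H^0(L)^-$, the subbundle $F^2\kv\subset\kv$ has corank
$$c=h^0(L)^-+m.$$
By the holomorphic Lefschetz formula,
\begin{equation}\label{eqn:count}
\dim T-c=h^0(L)^+-h^0(L)^--1-m=\tfrac k4(A.F)+{\rm const}.
\end{equation}
As $F\neq\emptyset$, this number is positive for $k\gg0$.

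\begin{lemma}\label{lem:torelli}
The period map of the pure variation $(H_t)_{t\in T}$ is an immersion.
\end{lemma}

\begin{proof}
Let $S=\{s=0\}$ be a member of $T$. We have $H^0(\kt_X|_S)=0$, because $H^0(\kt_X)=H^0(\Omega_X^2)=0$ and $k\gg0$. So a non-zero tangent vector to $T$ has a non-zero Kodaira--Spencer class $\kappa\in H^1(\kt_S)$. Suppose that $u\kappa=0$ in $H^1(\kt_S\otimes L)=H^1(\Omega_S^1)$ for all $u\in H^0(L)^-$. We show that $\kappa=0$.

By Serre duality, $\kappa$ is a linear form on $H^1(\kt_S\otimes L^2)$. For $k\gg0$ the normal bundle sequence gives a surjection
$$H^0(X,L^3)\to H^0(S,L^3)\to H^1(\kt_S\otimes L^2).$$
Let $\ell$ be the resulting linear form on $H^0(X,L^3)$. It vanishes on $sH^0(L^2)$ and on all sections that restrict on $S$ to $ds(\theta)$ with $\theta\in H^0(\kt_X\otimes L^2)$. By assumption it also vanishes on
$$H^0(L)^-\cdot H^0(L^2)=H^0(I_F\otimes L^3).$$
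This equality holds for $k\gg0$, since $H^0(A)^-$ generates $I_F\otimes A$ and $H^0(A)^+$ generates $A$.

The smooth surface $S$ is transversal to $F$. For $k\gg0$, sections of $\kt_X\otimes L^2$ on $S\cap F$ extend first to $F$ and then to $X$. So any section of $L^3$ can be made to vanish on $S\cap F$ by subtracting a lift of some $ds(\theta)$. After subtracting a multiple of $s$, it vanishes on $F$. Hence $\ell=0$ and $\kappa=0$.
\end{proof}

Fix a very general $t\in T$ and write $V=V_t$, $H=H_t$ and $S=S_t$. By the connected monodromy group we mean the identity component of the Zariski closure of the monodromy group.

\begin{lemma}\label{lem:monodromy}
{\rm i)} The connected monodromy group of $V$ is
$$G=\Hom(H,N)\rtimes\SO(H).$$
{\rm ii)} The same holds after pull-back to a resolution of any irreducible subvariety $T'\subset T$ of positive dimension that contains $t$.
\end{lemma}

\begin{proof}
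i) For $k\gg0$ the invariant sections of $L$ realize all invariant two-jets along any two orbits of $f$. The discriminant in $\PP(H^0(L)^+)$ therefore has one component whose general member has two nodes exchanged by $f$. The general member of any other component has a single node, which lies on $F$.

Take a general pencil through $S$, with base curve $\Gamma$ and a further smooth member $S'$. The thimbles of the pencil generate $H_3(X\setminus S',S\setminus\Gamma)$, see \cite{La}. As $H_1(S',\Gamma)=0$, they also generate $H_3(X,S)\cong H^3(X\setminus S)$. At a node on $F$, the involution acts on the thimble as ${\rm diag}(1,-1,-1)$ acts on a ball, so this thimble is invariant. Hence $V$ is spanned by the classes $\Delta_i-f\Delta_i$, where $\Delta_i$ and $f\Delta_i$ are the thimbles of a pair of nodes.

Put $\delta_i=\partial\Delta_i$. By the Picard--Lefschetz formula, the corresponding monodromy on $V$ is
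\begin{equation}\label{eqn:PL}
z\longmapsto z+(\partial z.\delta_i)(\Delta_i-f\Delta_i).
\end{equation}
On $H$ it induces the reflection in $\delta_i-f\delta_i$. These vectors span $H$ and lie in one monodromy orbit, as they come from one component of the discriminant. By \cite[\S4.4]{De}, a subgroup of ${\rm O}(H)$ that contains the reflections in a spanning orbit is finite or Zariski dense. Finite monodromy would make the period map constant, contrary to Lemma \ref{lem:torelli}.

So the Zariski closure of the monodromy on $V$ maps onto ${\rm O}(H)$. It acts trivially on $N$. The kernel is an ${\rm O}(H)$-stable subspace of $\Hom(H,N)$, hence equals $\Hom(H,N')$ for some $N'\subset N$. On $V/N'$ the monodromy acts through the reductive group ${\rm O}(H)$, so $N/N'$ is a trivial quotient representation of $V$. But \eqref{eqn:PL} sends $\Delta_i-f\Delta_i$ to its negative, so $V$ has no coinvariants. Thus $N'=N$.

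ii) By \cite[Thm.\ 1]{An}, the connected monodromy group of an admissible variation is a normal subgroup of its generic Mumford--Tate group. As $t$ is very general, the generic Mumford--Tate groups of $T$ and $T'$ both equal that of $V_t$. So the connected monodromy group $G'$ of $T'$ is normal in $G$. Its image in $\SO(H)$ is non-trivial by Lemma \ref{lem:torelli}, and hence is all of $\SO(H)$, since $\dim H\geq5$. Taking commutators with $\Hom(H,N)$ gives $G'=G$.
\end{proof}

We use the Ax--Schanuel theorem in the following form, see \cite[Thm.\ 1.1]{BT} and also \cite[Thm.\ A]{BCFN}.

\begin{theorem}\label{thm:AS}
Consider an admissible, graded polarizable variation of integral mixed Hodge structure on a smooth connected variety $T$, whose monodromy has connected Zariski closure $G$. Let $\Lambda$ be a flat leaf in its frame bundle and $P\to T$ the $G$-torsor obtained as the Zariski closure of $\Lambda$. Let $Z\subset P$ be an algebraic subvariety and $U$ an irreducible analytic component of $Z\cap\Lambda$ with
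$$\dim U>\dim T-{\rm codim}_PZ.$$
Then the Zariski closure of the image of $U$ in $T$ has connected monodromy group smaller than $G$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:moving}]
Replace $T$ by the \'etale double cover on which the monodromy lies in $G$. By Lemma \ref{lem:torelli}, there is a non-zero real class $\lambda\in H^{1,1}$. It satisfies $(\lambda.\lambda)<0$ by the Hodge index theorem. Lift it to $z\in F^2V_\CC$.

By Lemma \ref{lem:monodromy}, the orbit of $z$ under $G(\CC)$ is the hypersurface of all classes whose residue has square $(\lambda.\lambda)$. In every fibre of $\kv$, this hypersurface meets $F^2$ in a hypersurface of $F^2$. So the frames in $P$ that send $z$ into $F^2\kv$ form an algebraic subset $Z$ of pure codimension $c$.

Trivialize $\kv$ by parallel transport over a small ball $T_0$ around $t$, and consider
$$e:F^2\kv|_{T_0}\to V_\CC.$$
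Its fibre over $z$ is a piece of $Z\cap\Lambda$. Suppose a component of this fibre through $(t,z)$ had dimension greater than $\dim T-c$. By \eqref{eqn:count} it would have positive dimension, and Theorem \ref{thm:AS} would contradict Lemma \ref{lem:monodromy} ii). So the fibre has dimension $\dim T-c$ at $(t,z)$. This is the difference of the dimensions of source and target. Hence the image of $e$ contains a neighbourhood of $z$.

Choose a rational class $\xi\in H$ close to $\lambda$, a rational lift $z_\xi\in V$, and an integer $r>0$ such that $rz_\xi$ is integral. For all $w$ in a non-empty open subset of $N_\CC$ there is a point $t'\in T_0$ with $z_\xi-w\in F^2\kv_{t'}$. Then $r\xi$ is an integral $(1,1)$-class on $S_{t'}$. It is therefore the class of a divisor, which is homologous to zero on $X$. The Abel--Jacobi invariant of this divisor is the difference between an integral lift of $r\xi$ and a lift to $F^2$, see \cite[\S9]{Ja}. Up to sign, it equals $rw$.

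Thus the Abel--Jacobi image contains an open subset of the subtorus $J(N)$ of the intermediate Jacobian. One-cycles modulo algebraic equivalence form a countable group, so $J(N)$ lies in the image of the algebraically trivial cycles. This image is parametrized by the Jacobian of a curve $C$. Projecting the corresponding cycle to its anti-invariant part gives $\gamma$.
\end{proof}

\section{Spreading the curves}\label{sec:spread}

Let $M$ be a smooth connected quasi-projective variety with an involution $f$ and an $f$-linearized vector bundle $E$. Let $R$ be a finite-dimensional affine space of invariant sections of $E$, with direction space $\vec R$. Suppose that, over a dense open subset $R^\circ\subset R$, the family of zero loci $X_v^\circ\subset M$ embeds equivariantly as a dense open subset in a smooth projective family $\kx\to R^\circ$ of threefolds with involution.

\begin{proposition}\label{prop:spread}
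Assume the following.\\
{\rm i)} $\CH^*(M\times M)$ is spanned by external products.\\
{\rm ii)} $\vec R\to E_p\oplus E_q$ is surjective whenever $q\notin\{p,f(p)\}$.\\
{\rm iii)} The fibres $(X_v,f)$ satisfy the assumptions of Section \ref{sec:curves}, and $H^3(X_v,\QQ)^-\ne0$.\\
{\rm iv)} $D_v=X_v\setminus X_v^\circ$ is empty or a divisor. It has an equivariant resolution $\widetilde D_v$ with birationally ruled components and $H^1(\widetilde D_v,\QQ)^-=0$.

Then $f_*=\id$ on $\CH_0(X_v)$ for general $v$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:moving} to a very general fibre. The map $\gamma_*$ is a non-zero morphism of polarized Hodge structures of weight one from $H^1(C,\QQ)$ to $H^3(X_v,\QQ)^-(1)$. Up to sign, its adjoint is induced by the transpose ${}^t\gamma$. By positivity, $\gamma\circ{}^t\gamma$ has non-zero trace on $H^3(X_v,\QQ)^-$. On the other hand, it acts as zero on $\CH_0(X_v)$, since this action factors through $\CH^2(C)=0$.

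After shrinking $R^\circ$, the pair $(C,\gamma)$ extends over a connected finite \'etale cover of $R^\circ$. The trace is constant on this cover. Summing $\gamma\circ{}^t\gamma$ over the sheets gives a cycle
$$\mathcal Z\in\CH^3(\kx\times_{R^\circ}\kx)$$
such that each $\mathcal Z_v$ kills $\CH_0(X_v)$ and has non-zero trace on $H^3(X_v,\QQ)^-$.

By ii), the variety of triples $(v,p,q)$ with $v(p)=v(q)=0$ is an affine bundle over $M\times M\setminus(\Delta\cup\Gamma_f)$, where $\Gamma_f$ is the graph of $f$. So its Chow groups over this open set come from $M\times M$. By i) and the localization sequence, for general $v$ we obtain
$$\mathcal Z_v=\alpha\Delta+\beta\Gamma_f+Z_0+Z_1+Z_2\quad\text{in }\CH^3(X_v\times X_v).$$
Here $\alpha,\beta\in\QQ$, the cycle $Z_0$ is a sum of external products, $Z_1$ is supported on $D_v\times X_v$, and $Z_2$ is supported on $X_v\times D_v$.

Compose on both sides with $\pi=\frac12(\Delta-\Gamma_f)$. The cycle $Z_0$ acts as zero on $H^3$. The actions of $\pi Z_1\pi$ and $\pi Z_2\pi$ on $H^3$ factor through $H^3(\widetilde D_v)^-$ and $H^1(\widetilde D_v)^-$, which vanish by iv). Taking the trace on $H^3(X_v,\QQ)^-$ therefore gives $\alpha\neq\beta$.

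Now let the same relation act on $\CH_0(X_v)_0$. The cycles $\mathcal Z_v$, $Z_0$ and $Z_1$ act as zero. The image of $Z_2$ comes from algebraically trivial zero-cycles on $\widetilde D_v$. As the components of $\widetilde D_v$ are ruled, such cycles are determined by their Albanese class, so they are $f$-invariant by iv). Hence $(\alpha-\beta)\pi$ kills $\CH_0(X_v)_0$. In particular $[p]-[f(p)]=0$ for all $p\in X_v$.
\end{proof}

\section{Special elliptic threefolds}\label{sec:special}

Let $n\geq0$ be even. View the Hirzebruch surface $\FF_n$ as the toric surface with rays
$$u_1=(1,0),\quad u_2=(0,1),\quad u_3=(-1,n),\quad u_4=(0,-1)$$
and boundary curves $D_1,\dots,D_4$. Thus $(D_2.D_2)=-n$. Let $g_n$ be the element $(-1,-1)$ of the torus. It has four fixed points and acts by $-1$ on the tangent space at each of them.

The space $H^0(\omega^{-j})$ has a basis of monomials $\mu=(\mu_1,\mu_2)\in\mathbb Z^2$ with $\langle\mu,u_i\rangle\geq-j$ for all $i$. The monomial $\mu$ vanishes to order $\langle\mu,u_i\rangle+j$ along $D_i$. It is invariant if and only if $\mu_1+\mu_2$ is even. Adding the inequalities for $u_1$ and $u_3$ gives
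\begin{equation}\label{eqn:toric}
n\mu_2\geq-2j.
\end{equation}

\begin{lemma}\label{lem:eight}
Let $n\geq8$ and $j\in\{4,6\}$. Then every invariant section of $\omega^{-j}$ has multiplicity at least $j$ at the point $D_1\cap D_2$.
\end{lemma}

\begin{proof}
By \eqref{eqn:toric} we have $\mu_2\geq-1$, so $\mu_1+\mu_2\geq-j-1$. Both $j$ and $\mu_1+\mu_2$ are even, hence $\mu_1+\mu_2\geq-j$. The multiplicity of $\mu$ at the point is $\mu_1+\mu_2+2j$.
\end{proof}

For the rest of the section let $n\in\{0,2,4,6\}$. Put $\Sigma=D_2$ if $n>0$ and $\Sigma=\emptyset$ if $n=0$. Let $R$ be the affine space of equations
$$y^2+a_3y=x^3+a_4x+a_6,\qquad a_j\in H^0(\FF_n,\omega^{-j})^+,$$
and let $W_v\to\FF_n$, $v\in R$, be the corresponding projective fibrations. Let $M$ be the total space of $\omega^{-2}\oplus\omega^{-3}$ over $\FF_n\setminus\Sigma$, and let $E$ be the pull-back of $\omega^{-6}$.

\begin{lemma}\label{lem:special}
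For general $v\in R$, the threefold $W_v$ has an equivariant projective crepant resolution $X_v$. These resolutions form a family that satisfies the assumptions of Proposition \ref{prop:spread} for the involution $\tilde g_n$.
\end{lemma}

\begin{proof}
The variety $M$ is a vector bundle over $\PP^1\times\PP^1$ or an iterated vector bundle over $\PP^1$. This gives i).

The surface $\FF_n\setminus\Sigma$ is covered by toric charts $\mathbb A^2$, with coordinates $s_1,s_2$ say. Each chart is the non-vanishing locus of an invariant monomial $\sigma\in H^0(\omega^{-1})$. These monomials are $(-1,1)$ and $(n+1,1)$, together with $(\pm1,-1)$ if $n=0$. The sections $\sigma^6$, $\sigma^6s_1^2$, $\sigma^6s_1s_2$ and $\sigma^6s_2^2$ are regular and invariant. So the coefficient $a_6$ separates points of $M$ that lie over different orbits of $g_n$. The sections $\sigma^6$, $\sigma^4x$ and $\sigma^3y$ separate points in the same fibre. This proves ii).

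By Bertini's theorem the general $W_v$ is smooth away from $\Sigma$. Complete the square to write it as $y^2=x^3+ax+b$, and let $w$ be a local equation of $\Sigma$. Along $\Sigma$, \eqref{eqn:toric} gives the following.
\begin{itemize}
\item For $n=2$, the invariant monomial $(-1,-1)$ trivializes $\omega^{-1}$ near $\Sigma$. The threefold $W_v$ is smooth. Its restriction to $\Sigma$ is the product of $\Sigma$ with an elliptic curve, on which $\tilde g_n$ acts trivially.
\item For $n=4$, the monomial $(-4,-2)$ gives $a=w^2\cdot{\rm unit}$, and $w^4$ divides $b$. So $W_v$ has singularities of constant transversal type ${\rm D}_4$ along a copy of $\Sigma$.
\item For $n=6$, the monomial $(-6,-2)$ gives $b=w^4\cdot{\rm unit}$, and $w^3$ divides $a$. The transversal type is constantly ${\rm E}_6$.
\end{itemize}
Blowing up the singular locus repeatedly gives $X_v$, and this can be done in the family over an open subset of $R$. The complement of $W_v\cap M$ in $X_v$ consists of the zero section and the surfaces over $\Sigma$. All of them are rational, except for the product that occurs for $n=2$. This proves iv).

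The canonical bundle of $X_v$ is trivial, and $H^1(X_v,\ko)=0$ by the Leray spectral sequence. The involution $\tilde g_n$ is symplectic and has fixed points on the zero section. Its fixed locus $F$ is a disjoint union of smooth curves in the fibres over the four fixed points of $g_n$. These curves have genus at most one, so the topological Euler number $\chi(F)$ is non-negative.

Adding small multiples of the non-invariant monomials to $a$ and $b$ does not change the singularities. So $X_v$ deforms to the resolved general Weierstrass model over $\FF_n$. Its Euler number is $-480$, $-480$, $-528$, $-624$ for $n=0,2,4,6$, see \cite{MV}. The anti-invariant cohomology of $X_v$ thus has Euler characteristic $\frac12(\chi(X_v)-\chi(F))<0$. Since $b_1=b_5=0$, we get $H^3(X_v,\QQ)^-\neq0$. This proves iii).
\end{proof}

\begin{corollary}\label{cor:special}
Let $(\FF_n,g_n,a,b)$ be a Weierstrass datum with $n\in\{0,2,4,6\}$ such that $W$ has canonical singularities. Then \eqref{eqn:goal} holds.
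\end{corollary}

\begin{proof}
By Lemma \ref{lem:special} and Proposition \ref{prop:spread}, we have $[p]=[\tilde g_n(p)]$ in $\CH_0(W_v)$ for general $v$ and all $p\in W_v$. The family $(W_v)_{v\in R}$ is flat and projective and contains $W$. Join a given point of $W$ to a point of a general fibre by an irreducible curve in the total space. Specialization along this curve \cite[\S20.3]{Fu} gives the same relation in $\CH_0(W)$.

The fibres of $\widetilde W\to W$ are rationally chain connected by \cite{HM}. Every curve in $W$ is dominated by a curve in $\widetilde W$. So a class in the kernel of $\CH_0(\widetilde W)\to\CH_0(W)$ is a sum of cycles of degree zero in fibres, and hence vanishes. Thus the relation holds on $\widetilde W$.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a model $(B,g,a,b)$ of $(X,f)$ by Proposition \ref{prop:jac}. We have to prove \eqref{eqn:goal}, and may assume $g\neq\id$. After equivariant contractions, the pair $(B,g)$ is minimal. By \cite[Thm.\ 1.4]{BB} it is then one of the following:
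\begin{itemize}
\item a $\PP^1$-bundle over $\PP^1$, with $g$ acting non-trivially on the base;
\item a conic bundle, with $g$ acting trivially on the base;
\item $\PP^2$ with a linear involution, or $\PP^1\times\PP^1$ with the exchange of factors;
\item a del Pezzo surface with its Geiser or Bertini involution.
\end{itemize}
If $g$ fixes a curve pointwise, Proposition \ref{prop:curve} applies. This covers all cases but the first.

So let $B=\FF_n$, with $g$ preserving a ruling and having only isolated fixed points. Then $g$ is a semisimple element of the connected group ${\rm Aut}^0(\FF_n)$, and we may assume that it lies in the standard torus. A point of order two of the torus corresponds to a non-zero vector $u\in(\mathbb Z/2)^2$. It fixes $D_i$ pointwise exactly when $u\equiv u_i$ modulo $2$. Hence $u=(1,1)$ and $n$ is even, that is, $g=g_n$.

If $n\geq8$, Lemma \ref{lem:eight} allows us to blow up the point $D_1\cap D_2$. The exceptional curve is fixed pointwise, so Proposition \ref{prop:curve} applies again. If $n\leq6$, we conclude by Corollary \ref{cor:special}, as the threefold $W$ of a model has canonical singularities.
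\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ci}]
Let $E$ be the direct sum of the line bundles that define $X$, and let $R=H^0(M,E)^+$. Let $R^\circ$ be the open set of sections with smooth three-dimensional zero locus. In Proposition \ref{prop:spread}, condition i) follows from the cell decomposition and ii) from very ampleness on $M/f$. Condition iii) holds for $X$ and is invariant under deformation, and in iv) the boundary is empty. So $f_*=\id$ on $\CH_0(X_v)$ for general $v$. By specialization the same holds for $X$.
\end{proof}

\section{Further comments}\label{sec:comments}

The four families of Section \ref{sec:special} are not covered by the argument of Proposition \ref{prop:curve}. For instance, for $n=0$ and general coefficients the involution $-\tilde g$ has sixteen isolated fixed points. The quotient has terminal singularities and a torsion canonical class, so it is not uniruled. Theorem \ref{thm:main} shows that all its points are nevertheless rationally equivalent, as on an Enriques surface.

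Theorem \ref{thm:ci} applies, for example, to smooth intersections of four invariant quadrics in $\PP^7$, where $f$ changes the sign of two coordinates. For general quadrics the fixed locus is a curve of genus $17$. As $\chi(X)=-128$, this gives $\dim H^3(X,\QQ)^-=48$. These threefolds have Picard number one and carry no fibration.

Three things prevent a proof of the general statement. First, Proposition \ref{prop:spread} needs a linear family of equations, which an arbitrary Calabi--Yau threefold is not known to have. Secondly, the number \eqref{eqn:count} is negative for a free involution. In Theorem \ref{thm:main} this does no harm, because the induced involution of the Jacobian fibration always has fixed points. Thirdly, for an automorphism of prime order $p\geq3$ a rational Hodge class has to be orthogonal to $p-1$ eigenspaces of two-forms. Each of them has roughly the dimension of the invariant linear system, so the count fails.

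\end{document}
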